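\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,esint}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\cL{\mathscr L}\newcommand\cR{\mathscr R}\newcommand\cP{\mathscr P}
\newcommand\cH{\mathscr H}\newcommand\cN{\mathscr N}\newcommand\cX{\mathscr X}
\newcommand\cW{\mathscr W}\newcommand\cG{\mathscr G}\newcommand\cE{\mathscr E}
\newcommand\BR{\mathbb R}\newcommand\BE{\mathbb E}\newcommand\BG{\mathbb G}
\newcommand\bU{\mathbf U}\newcommand\bF{\mathbf F}\newcommand\by{\mathbf y}\newcommand\be{\mathbf e}
\newcommand\sN{\mathsf N}\newcommand\sX{\mathsf X}\newcommand\stp{\mathsf s}
\newcommand\wrt{\,\mathrm d}\newcommand\vep{\varepsilon}
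\newcommand\Nabla{\boldsymbol\nabla}\newcommand\loc{\mathrm{loc}}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Riesz--Hardy spaces]{Riesz transforms and Hardy spaces\\ on manifolds modelled on nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{42B30, 58J35, 22E30, 35H20, 35B27}
\keywords{Hardy space, Riesz transform, quasi-isometry, polynomial growth, H\"ormander vector fields, homogenisation.}

\begin{abstract}
We prove that the atomic Hardy space $H^1(M)$ is the space of all integrable functions with integrable Riesz transform in three settings: on every Riemannian manifold with bounded geometry that is quasi-isometric to a group of polynomial growth, for every sub-Laplacian on a Lie group of polynomial growth, and for every system of H\"ormander vector fields on a compact manifold. In the last two settings the operator may have bounded measurable coefficients. The subharmonicity argument of Stein and Weiss is replaced by an entropy inequality and a rigidity estimate obtained by homogenisation.
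\end{abstract}

\maketitle

\section{Introduction}

The oldest description of the Hardy space $H^1(\BR^n)$ is by singular integrals: an integrable function belongs to $H^1(\BR^n)$ exactly when its Riesz transforms are integrable. This comes from the work of E.M.~Stein and G.~Weiss \cite{SW} and of C.~Fefferman and Stein \cite{FS}. The atomic, maximal and square function descriptions have since been carried over to doubling spaces with a Poincar\'e inequality, and beyond \cite{CW,AMR,HLMMY,DKKP}. On such spaces the Riesz transform $\cR=\nabla\cL^{-1/2}$ of the Laplacian $\cL$ maps $H^1$ to $L^1$ \cite{Ru}. The converse has been much harder to export.

Two methods have been used. The first, due to Stein and Weiss, rests on the subharmonicity of certain powers of the gradient of a harmonic function. On a manifold this comes from Bochner's formula. Building on work of M.~Dindo\v s \cite{Di}, S.~Meda and G.~Veronelli \cite{MV} used it to prove that the local Hardy space $\mathfrak h^1(M)$ is characterised by the local Riesz transform $\nabla(\tau+\cL)^{-1/2}$ whenever $M$ has \textit{bounded geometry}. This means that $M$ is complete, connected and noncompact, with Ricci curvature bounded below and positive injectivity radius. Negative curvature is paid for by the translation $\tau$, so the argument gives no information at large scales.

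The second method is the constructive one of A.~Uchiyama \cite{U}, which needs regular kernels. M.~Christ and D.~Geller \cite{CG} extended it to sub-Laplacians on stratified groups, and their theorem was transferred to Grushin operators in \cite{DJ}. See \cite{DH,MMM} for recent results in other settings, and \cite{SV} for a group of exponential growth on which the characterisation fails.

The global \textit{Riesz--Hardy space}
\[
H^1_{\cR}(M):=\{f\in L^1(M): |\cR f|\in L^1(M)\}
\]
was identified by A.~Martini, Meda, M.~Vallarino and Veronelli \cite{MMVV} when $M$ has bounded geometry and a spectral gap. They remark that there are very few manifolds on which this space has been described, and they ask whether it agrees with the maximal Hardy space when $M$ is doubling and has bounded geometry.

Our main result, Theorem~\ref{t: main}, states that $H^1_\cR(M)=H^1(M)$ in each of the following cases:
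\begin{enumerate}
\item[(i)] $M$ has bounded geometry and is quasi-isometric to a group of polynomial growth;
\item[(ii)] $M$ is a connected Lie group of polynomial growth, with any left invariant system of H\"ormander vector fields;
\item[(iii)] $M$ is a compact manifold, with any system of H\"ormander vector fields.
\end{enumerate}
In (ii) and (iii) the operator is $\sum X_i^*a_{ij}X_j$, where $(a_{ij})$ is merely measurable, symmetric and uniformly elliptic.

In (i) the hypothesis at infinity is purely coarse: no symmetry, periodicity or decay of the curvature is assumed. This answers the question of \cite{MMVV} for that class, and is the global counterpart of the theorem of \cite{MV}, which we use at small scales. Cases (ii) and (iii) extend the theorem of Christ and Geller to all Lie groups of polynomial growth and to the setting of L.P.~Rothschild and Stein \cite{RS}. We know of no such extension in the literature, even for smooth coefficients. Arbitrary doubling manifolds are not treated here.

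We now describe the proof. Write $f=\cL^{1/2}g$, and let $\bU$ be the componentwise Poisson integral of $(f,\cX_1g,\dots,\cX_mg)$, where the $\cX_j$ are suitable derivatives. By convexity of the norm, an $L^1$ bound on the boundary forces $\bU$ to have almost constant direction on most Whitney regions. We blow up there. The limit solves an oblique derivative problem on a Carnot group, and is constant by a Liouville theorem. So $\bU$ oscillates little wherever its direction does, provided that the coefficients are close to their homogenised values. The exceptional regions satisfy a Carleson condition, but with a large constant, so they cannot be absorbed directly. We therefore follow $\log|\bU|$ through many dyadic levels. The main term is counted once at each level, and the Carleson error only once.

Several ingredients are borrowed. The use of convexity goes back to S.~Janson \cite{Ja}, and that of running maxima to \cite{BGS}. Blowing up where the direction is constant is the starting point of G.~De Philippis and F.~Rindler \cite{DR}. The skew-adjointness behind our Liouville theorem is also exploited in \cite{CG}. From homogenisation we take subadditive energies \cite{DM,AS}, oscillating test functions \cite{MT} and the compactness method \cite{AL}; these techniques were brought to groups of polynomial growth by G.~Alexopoulos \cite{Al}.

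Section~\ref{s: Background} fixes the setting and defines rigidity. Sections~\ref{s: Liouville} and~\ref{s: Correctors} contain the Liouville theorem and the estimates for the correctors, from which rigidity is derived in Section~\ref{s: Rigidity}. In Section~\ref{s: Maximal} we show that rigidity controls the area function. The three cases above are treated in Section~\ref{s: Riesz}.

The letter $C$ stands for a constant that may change at each occurrence, and subscripts record dependence on parameters. All functions are real valued.

\section{Background material and preliminary estimates}\label{s: Background}

\subsection{Standing assumptions}
Throughout, $M$ is a connected manifold with a smooth positive measure $\mu$, and it carries one of the following structures:
\begin{enumerate}
\item[(a)] a complete Riemannian metric, with gradient $\nabla$ and distance $d$;
\item[(b)] smooth vector fields $X_1,\dots,X_m$ satisfying H\"ormander's condition, with complete control distance $d$, and a measurable symmetric matrix $(a_{ij})$ whose eigenvalues lie between two positive constants. Here $\nabla u:=(X_1u,\dots,X_mu)$, and inner products are taken with respect to $(a_{ij})$.
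\end{enumerate}
Let $\cL$ be the self-adjoint operator associated to the form $\int|\nabla u|^2\wrt\mu$. Set $\cH_t:=e^{-t\cL}$ and $\cP_t:=e^{-t\sqrt\cL}$. We assume that for all balls $B=B(x,r)$
\begin{equation}\label{f: PI}
\mu(B(x,1))\asymp1,\quad \mu(2B)\le C\mu(B),\quad \int_B|u-u_B|\wrt\mu\le Cr\int_B|\nabla u|\wrt\mu .
\end{equation}
A function on an open subset of $M\times\BR$ is \textit{harmonic} if it is a weak solution of $\partial_t^2V=\cL V$. We write $\Nabla:=(\nabla,\partial_t)$. The following consequences of \eqref{f: PI} are standard \cite{SC,St}.
\begin{enumerate}
\item[(i)] The heat kernel is conservative and H\"older continuous, of some order $\alpha$ in $(0,1)$, and has two-sided Gaussian bounds. By subordination, the Poisson kernel satisfies $|t\partial_tp_t|\le Cp_t$ and
\begin{equation}\label{f: Poisson}
p_t(x,y)\asymp\frac{t}{(t+d(x,y))\,\mu(B(x,t+d(x,y)))}.
\end{equation}
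\item[(ii)] If $\mathbf B$ is a ball of radius $r$ in $M\times\BR$ and $V$ is harmonic in $2\mathbf B$, then
\begin{equation}\label{f: Moser}
\sup_{\mathbf B}|V|+r^\alpha[V]_{C^\alpha(\mathbf B)}+r\Big(\fint_{\mathbf B}|\Nabla V|^2\Big)^{1/2}\le C\fint_{2\mathbf B}|V|.
\end{equation}
\item[(iii)] Caccioppoli's inequality on balls of radius $\sqrt t$, the Gaussian bounds and \eqref{f: PI} give
\begin{equation}\label{f: heat gradient}
\|\nabla\cH_tg\|_1\le C\|\nabla g\|_1\qquad\forall t>0.
\end{equation}
\end{enumerate}

\subsection{The Hardy space and the Riesz transform}
We denote by $H^1(M)$ the atomic space of \cite{CW}, which contains the constants if $M$ is compact. For an interval $I$ set
\[
S_If(x):=\Big(\int_I\fint_{B(x,t)}|t\partial_t\cP_tf|^2\wrt\mu\,\frac{\mathrm dt}t\Big)^{1/2},
\]
and let $S:=S_{(0,\infty)}$. Set also $\cP^*f(x):=\sup_{d(x,y)<t}|\cP_tf(y)|$. It is well known \cite{FS,AMR,HLMMY,DKKP} that
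\begin{equation}\label{f: known}
\|\cP^*f\|_1+\|Sf\|_1\le C\|f\|_{H^1},\qquad \|f\|_{H^1}\le C(\|f\|_1+\|Sf\|_1),
\end{equation}
the latter for $f$ in $H^1\cap L^2$.

Fix a point $o$. For $f$ in $L^1(M)$ define, modulo constants,
\[
\cL^{-1/2}f:=\frac1{\sqrt\pi}\int_0^\infty\big[\cH_sf-\mathbf 1_{\{s>1\}}\cH_sf(o)\big]\frac{\mathrm ds}{\sqrt s};
\]
if $M$ is compact, we first subtract the mean of $f$. The integral converges in $L^1_\loc$. Indeed, if $M$ is noncompact, then balls of radius $r\ge1$ have measure at least $r/C$, so the bracket is at most $Cd(\cdot,o)^\alpha s^{-(1+\alpha)/2}\|f\|_1$ for $s>1$. If $M$ is compact, the bracket decays exponentially. As in \cite{MMVV}, $\cR f$ is the distributional gradient of $\cL^{-1/2}f$.

A family $\cX=(\cX_1,\dots,\cX_m)$ of linear maps from $W^{1,1}_\loc$ to $L^1_\loc$ is \textit{admissible} if
\[
\|\cX g\|_1\le C\|\nabla g\|_1\qquad\text{and}\qquad\|\cX\cL^{-1/2}f\|_{H^1}\le C\|f\|_{H^1}.
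\]

\begin{lemma}\label{l: admissible}
The following hold:
\begin{enumerate}
\item[(i)] $\cR$ is bounded from $H^1(M)$ to $L^1(M)$;
\item[(ii)] $\cX$ is admissible if $\int\cX g\wrt\mu=0$ for all $g$ in $W^{1,1}(M)$, and either $|\cX g|\le C|\nabla g|$ or $|\cX g(x)|\le C\int_{B(x,C)}|\nabla g|\wrt\mu$;
\item[(iii)] if $M$ is compact and of type {\rm(b)}, then $(X_1,\dots,X_m)$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a$ be an atom with vanishing integral, associated to a ball $B$ of radius $r$, and set $b:=\cL^{-1/2}a$. The Gaussian and H\"older bounds and Caccioppoli's inequality give (compare \cite{Ru})
\[
\|\nabla\cH_sa\|_{L^2(M\setminus2^iB)}\le Cs^{-1/2}(r/\sqrt s)^\alpha e^{-4^ir^2/(Cs)}\mu(2^iB)^{-1/2}\qquad\forall i\ge2.
\]
Hence $\|\nabla b\|_{L^2(M\setminus2^iB)}\le C2^{-i\alpha}\mu(2^iB)^{-1/2}$. Moreover $\|\nabla b\|_2=\|a\|_2$, and (i) follows.

In (ii) each $\cX\cH_sa$ has integral zero, hence so has $\cX b$. Thus $\cX b$ is a bounded multiple of a molecule, at scale $r$ or $\max(r,1)$ respectively.

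In (iii) we have $|\int X_jb\wrt\mu|\le C\|b\|_1\le Cr^\alpha$. So $X_jb$ is a multiple of a molecule plus $O(r^\alpha)\mathbf 1_B/\mu(B)$. The last function is bounded in $H^1$, because the norm of $\mathbf 1_B/\mu(B)$ grows only like $\log(1/r)$.
\end{proof}

\subsection{Estimates for harmonic functions}
We endow $\Sigma:=M\times(0,\infty)$ with the measure $\mathrm d\lambda:=\mathrm d\mu\,\mathrm dt/t$. For $Z=(x,t)$ in $\Sigma$, a function $V$ on $\Sigma$ and $1\le R\le\infty$, set
\begin{gather*}
\cW(Z):=B(x,t/4)\times(3t/4,5t/4),\qquad \osc_ZV:=\sup_{\cW(Z)}|V-V(Z)|,\\
[V]_{Z,R}:=\sum_{1\le2^i\le R}2^{-i}\int_0^R\fint_{B(x,2^it)}|V(y,st)|\wrt\mu(y)\,\frac{\mathrm ds}{\sqrt s\,(1+s)^2},\\
\BE_ZV:=\frac1{\sqrt2}\int_0^{1/2}\cP_{(1-\theta)t}[V(\cdot,\theta t)](x)\,\frac{\mathrm d\theta}{\sqrt\theta}.
\end{gather*}
Thus $\BE_Z$ is the expectation with respect to a probability measure on $\Sigma$.

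\begin{lemma}\label{l: EZ}
If $V$ is the Poisson integral of a function in $L^1+L^\infty$, then $\BE_ZV=V(Z)$ and
\[
\sup_{\cW(Z)}|V|+[V]_{Z,\infty}\le C\,\BE_Z|V|.
\]
\end{lemma}

\begin{proof}
The identity is the semigroup property. If $s'\le\min(s,t/2)$, then $|V(\cdot,s)|\le\cP_{s-s'}|V(\cdot,s')|$. By \eqref{f: Poisson}, $p_{s-s'}(y,\cdot)\le Cp_{t-s'}(x,\cdot)$ when $(y,s)$ is in $\cW(Z)$, and this bounds the supremum.

Again by \eqref{f: Poisson}, the sum over $i$ in $[V]_{Z,\infty}$ is comparable to $\cP_t|V(\cdot,st)|(x)$. For $s\le1/2$ we may replace $\cP_t$ by $\cP_{t-st}$. For $s>1/2$ we use $p_{t+st-s'}\le C(1+s)p_{t-s'}$.
\end{proof}

\begin{lemma}\label{l: trace}
Suppose that $V$ is harmonic on $\Omega\times(0,\infty)$ and that $V(\cdot,s)\to F$ in $L^1_\loc(\Omega)$ as $s\to0$. If $\phi$ is Lipschitz and the closed $t$-neighbourhood $E$ of its support is compact in $\Omega$, then
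\[
\Big|\int\big[F-2V(\cdot,t)+V(\cdot,2t)\big]\phi\wrt\mu\Big|\le C\|\nabla\phi\|_\infty\int_0^{3t}\!\!\int_E|V|\wrt\mu\wrt s.
\]
\end{lemma}

\begin{proof}
The function $s\mapsto\int V(\cdot,s)\phi\wrt\mu$ has second derivative $\int\nabla V(\cdot,s)\cdot\nabla\phi\wrt\mu$. Hence the left hand side is at most $\int_0^{2t}\int s|\nabla V||\nabla\phi|\wrt\mu\wrt s$. Now apply \eqref{f: Moser} on Whitney balls.
\end{proof}

We call $\beta\ge0$ a \textit{Carleson function} if $\int_0^r\int_{B(x,r)}\beta^2\wrt\lambda\le C\mu(B(x,r))$ for all balls. A \textit{weight} is a nonnegative function $\cN$ on $M\times[0,\infty)$ such that $\sN:=\int\cN(\cdot,0)\wrt\mu$ is finite and
\begin{equation}\label{f: weight}
\cN(x,t)\le\cN(y,s)\qquad\text{whenever }t\ge s+d(x,y).
\end{equation}
The nontangential maximal function of a weight is at most $\cN(\cdot,0)$. So Carleson's embedding theorem gives $\int\cN\beta^2\wrt\lambda\le C_\beta\,\sN$ for every Carleson function $\beta$.

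\begin{lemma}\label{l: telescoping}
The following hold:
\begin{enumerate}
\item[(i)] let $\cN$ be a weight, and let $\Phi(Z,n)$ be nondecreasing and $\Lambda$-Lipschitz in $n\ge0$, with $\Phi(Z,0)=0$. Then, for $0<t_1<t_2<\infty$,
\[
\int_{M\times(t_1,t_2)}\big[\BE_Z\Phi(\cdot,\cN(Z))-\Phi(Z,\cN(Z))\big]\wrt\lambda(Z)\le C\Lambda\sN;
\]
\item[(ii)] if $\widehat h$ is the Poisson integral of a bounded function, then $Z\mapsto\BE_Z|\widehat h-\widehat h(Z)|$ is a Carleson function.
\end{enumerate}
\end{lemma}

\begin{proof}
First we prove (i). Observe that
\[
\Phi(Z',\cN(Z))\le\Phi(Z',\cN(Z'))+\Lambda\big(\cN(Z)-\cN(Z')\big)_+ .
\]
The function $\phi(t):=\int\Phi((x,t),\cN(x,t))\wrt\mu(x)$ takes values in $[0,\Lambda\sN]$. Hence
\[
\int_{t_1}^{t_2}[\phi(\theta t)-\phi(t)]\,\frac{\mathrm dt}t\le\Lambda\sN\log(1/\theta).
\]
Since $\cP_t$ preserves integrals, averaging in $\theta$ disposes of the first summand. If $Z'=(y,\theta t)$, then $\cN(Z')\ge\cN(x,t+d(x,y))$. So, by \eqref{f: Poisson},
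\[
\BE_Z(\cN(Z)-\cN)_+\le C\sum_{i\ge1}2^{-i}\big[\cN(x,t)-\cN(x,2^it)\big].
\]
The integral of the last bracket against $\mathrm dt/t$ is at most $i\,\cN(x,0)$, and (i) follows.

To prove (ii), note that the square of the function is at most $\BE_Z\widehat h^2-\widehat h(Z)^2$. Apply (i) with $\Phi(Z,n)=n\,\widehat h(Z)^2$ and $\cN(y,t)=(3-(d(x,y)+t)/r)_+$.
\end{proof}

\subsection{Rigidity}
Fix a family $\cX$. A \textit{system} on an open set $\Omega$ consists of a function $g$ in $W^{1,1}_\loc(M)$ and of harmonic functions $u$ and $\bU=(w,U_1,\dots,U_m)$ on $\Omega\times(0,\infty)$ such that
\[
w=-\partial_tu,\qquad u(\cdot,s)\to g,\qquad U_j(\cdot,s)\to\cX_jg,
\]
the limits being in $L^1_\loc(\Omega)$ as $s\to0$. Given $Z$, we write $\bU^\perp$ for the component of $\bU$ orthogonal to the fixed vector $\bU(Z)$.

\begin{definition}\label{d: rigid}
We say that $\cX$ is \textit{rigid at small} (respectively \textit{large}) \textit{scales} if there is $\kappa>0$ with the following property, where $\varrho(t):=\min(t,1/t)^\kappa$. For all positive $K$ and $\eta$ there exist $R$, $C$ and a Carleson function $\beta$ such that
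\begin{equation}\label{f: rigid}
\begin{aligned}
\osc_Z\bU\le{}&\eta\,[\bU-\bU(Z)]_{Z,R}+C\,[\bU^\perp]_{Z,R}+C\beta(Z)|w(Z)|\\
&+C\varrho(t)\Big(|w(Z)|+\fint_{B(x,2Rt)}|\nabla g|\wrt\mu\Big)
\end{aligned}
\end{equation}
for every $Z=(x,t)$ with $t\le2$ (respectively $t\ge1/2$) and every system on $B(x,2Rt)$ such that $|\bU|\le K|w(Z)|$ on $\cW(Z)$.
\end{definition}

Note that \eqref{f: rigid} is trivial for $t$ in a compact subset of $(0,\infty)$.

\section{A Liouville theorem on Carnot groups}\label{s: Liouville}

Let $\BG$ be a Carnot group of step $\stp$ and homogeneous dimension $q$, in exponential coordinates. We write $\delta_r$ for its dilations and $|\xi|$ for the control distance from $0$. Let $Y_1,\dots,Y_m$ be a basis of the first layer, viewed as left invariant fields, and let $\xi_1,\dots,\xi_m$ be the corresponding coordinates.

\begin{proposition}\label{p: Liouville}
Suppose that $(\bar a_{ij})$ is symmetric and positive definite, that $Y$ is in the first layer, and that
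\begin{equation}\label{f: growth}
\int_0^\infty\!\!\int_\BG\frac{|V(\xi,t)|}{(1+|\xi|)^{q+1}(1+t)^3}\wrt\xi\wrt t<\infty .
\end{equation}
Suppose further that $\partial_t^2V+\sum\bar a_{ij}Y_iY_jV=0$, and that $(\partial_tV-YV)(\cdot,t)\to0$ in the sense of distributions as $t\to0$. Then $V$ is constant.
\end{proposition}

\begin{proof}
The hypotheses are preserved by left translations, hence by convolution on the left with a test function. So we may assume that $V$ is smooth in $\xi$. The equation then shows that $V$ is smooth up to $t=0$ and has polynomial growth.

Set $T_R:=\{|\xi|<R\}\times(0,R)$, and let $\theta$ be a smooth cut-off adapted to $T_R$ and $T_{2R}$. Test the equation with $\theta^2V$. Since $Y$ is skew-adjoint, the boundary term is
\[
-\int_{t=0}\theta^2\,V\,YV=\int_{t=0}\theta\,(Y\theta)\,V^2=-\iint\partial_t\big(\theta\,(Y\theta)\,V^2\big).
\]
The last integral is at most $C\iint_{T_{2R}}(R^{-2}V^2+R^{-1}\theta|V||\partial_tV|)$. Absorbing, we obtain
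\[
\|Y_jV\|_{L^2(T_R)}\le CR^{-1}\|V\|_{L^2(T_{2R})}.
\]

For $\zeta$ in $\BG$, the function $\Delta_\zeta V(\xi,t):=V(\zeta\xi,t)-V(\xi,t)$ satisfies the same hypotheses. If $|\xi|\le R$ and $R\ge1$, then the distance from $\xi$ to $\zeta\xi$ is $|\xi^{-1}\zeta\xi|\le C_\zeta R^{1-1/\stp}$. The pointwise form of Poincar\'e's inequality \cite{HaK} and the maximal theorem therefore give
\[
\|\Delta_\zeta V\|_{L^2(T_R)}\le C_\zeta R^{-1/\stp}\|V\|_{L^2(T_{CR})}.
\]
Iterating and letting $R\to\infty$, we see that all differences of $V$ of some order $n$ vanish.

Suppose that $n\ge2$, and let $V'$ be a difference of order $n-2$. Then $V'(\cdot,t)-V'(0,t)$ is a homomorphism, hence a linear function of $\xi_1,\dots,\xi_m$. It vanishes by \eqref{f: growth}. So the differences of order $n-1$ vanish too. By descending induction $V$ depends only on $t$, and then $V''=0$ and $V'(0)=0$, where the primes now denote derivatives.
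\end{proof}

\section{Estimates for the correctors}\label{s: Correctors}

In this section $M$ is noncompact, and $\omega_1,\dots,\omega_m$ are bounded measurable sections of the bundle in which $\nabla$ takes its values.

By \cite{HK}, there are $\tau$ in $(0,1)$ and finitely many systems of dyadic cubes with the following properties. In each system the cubes of generation $n$ partition $M$, refine the previous generation, contain a ball of radius $\tau^n/C$ and have diameter at most $C\tau^n$. Every ball of radius $r$ lies in a cube of one of the systems with $\tau^n\le Cr$.

For a cube $Q$ of generation $n$, let $W_0(Q)$ be the space $W_0^{1,2}$ of its interior. By \eqref{f: PI},
\begin{equation}\label{f: Friedrichs}
\|\chi\|_2\le C\tau^n\|\nabla\chi\|_2\qquad\forall\chi\in W_0(Q).
\end{equation}
Let $\chi_i^Q$ be the element of $W_0(Q)$ for which $J_i^Q:=\omega_i+\nabla\chi_i^Q$ is orthogonal to $\nabla W_0(Q)$. Set
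\begin{equation}\label{f: abar}
\bar a_{ij}^Q:=\fint_QJ_i^Q\cdot J_j^Q\wrt\mu=\fint_QJ_i^Q\cdot\omega_j\wrt\mu .
\end{equation}
These matrices are nonnegative and uniformly bounded. Within a fixed system, denote by $\chi^n$, $J^n$ and $\bar a^n$ the functions equal to $\chi^Q$, $J^Q$ and $\bar a^Q$ on each cube $Q$ of generation $n$. For such a cube define
\[
\beta(Q)^2:=\sum_{l\ge0}\tau^l\fint_Q\big(|J^{n+l+1}-J^{n+l}|^2+|\bar a^{n+l+1}-\bar a^{n+l}|^2\big)\wrt\mu .
\]

\begin{lemma}\label{l: correctors}
For every cube $Q$ of generation $n$ the following hold:
\begin{enumerate}
\item[(i)] $\sum_{Q'\subseteq Q}\beta(Q')^2\mu(Q')\le C\mu(Q)$, the sum being over the descendants of $Q$;
\item[(ii)] $\fint_Q|\chi^Q|^2\wrt\mu\le C\tau^{2n}\beta(Q)^2$;
\item[(iii)] $\fint_Q(|J^{n+l}-J^n|^2+|\bar a^{n+l}-\bar a^n|^2)\wrt\mu\le C\tau^{-l}\beta(Q)^2$ for all $l\ge0$.
\end{enumerate}
\end{lemma}

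\begin{proof}
Fix $p$ in $\BR^m$, and set $J_p^l:=\sum p_iJ_i^l$ and $b_l:=\bar a^lp\cdot p$. On a cube $Q'$ of generation $l$, the function $\chi^{l+1}-\chi^l$ belongs to $W_0(Q')$. By orthogonality,
\[
\int_{Q'}(b_{l+1}-b_l)\wrt\mu=\int_{Q'}|J_p^{l+1}-J_p^l|^2\wrt\mu\ge0 .
\]
Since $b_l$ is a nonnegative constant on $Q'$, it follows that $\int_{Q'}(b_{l+1}-b_l)^2\le\int_{Q'}(b_{l+1}^2-b_l^2)$. Both relations telescope, and the $b_l$ are uniformly bounded. Polarising in $p$ gives (i).

To prove (ii), write $\chi^n=\sum_{l\ge n}(\chi^l-\chi^{l+1})$, apply \eqref{f: Friedrichs} on the cubes of generation $l$, and use Schwarz's inequality. Schwarz's inequality also gives (iii).
\end{proof}

\section{Carnot frames and rigidity}\label{s: Rigidity}

In this section $M$ is noncompact. To \textit{rescale} at a ball $B=B(x,r)$ means to replace $d$, $\nabla$ and $\cX$ by $d/r$, $r\nabla$ and $r\cX$.

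\begin{definition}\label{d: frame}
A family $\cX$ is a \textit{Carnot frame at small} (respectively \textit{large}) \textit{scales} if there exist a Carnot group $\BG$, bounded sections $\omega_1,\dots,\omega_m$, positive constants $C_0$ and $\kappa_0$ and a measurable function $h$, with $1/C_0\le h\le C_0$, such that the following holds.

To each ball $B=B(x,r)$ are attached a map $\Pi$ into $\BG$, with $\Pi(x)=0$, and a constant multiple of $\mu$, still denoted by $\mu$. Rescale at $B$, and set $\sigma:=r^{\kappa_0}$ (respectively $\sigma:=r^{-\kappa_0}$). For every $R\ge1$, if $\sigma$ is small enough in terms of $R$, then $\Pi$ is defined on $B(x,R)$, has Lipschitz coordinates there, and satisfies
\begin{equation}\tag{C1}
d(y,z)/C_0-C_R\sigma\le|\Pi(y)^{-1}\Pi(z)|\le C_0\,d(y,z)+C_R\sigma .
\end{equation}
Moreover, let $\phi$ be smooth and supported in $\{|\xi|<R/(4C_0)\}$, and let $\phi^\flat$ be $\phi\circ\Pi$ on $B(x,R)$ and $0$ elsewhere. Then, for all $g$ in $W^{1,1}_\loc$,
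\begin{gather}
\Big|\nabla\phi^\flat-\sum_j(Y_j\phi)^\flat\omega_j\Big|\le C_R\sigma\|\phi\|_{C^2},\tag{C2}\\
\Big|\int\phi^\flat h\wrt\mu-\int_\BG\phi\wrt\xi\Big|\le C_R\sigma\|\phi\|_{C^2},\tag{C3}\\
\Big|\int\big[\phi^\flat\cX_jg+(g-g_B)(Y_j\phi)^\flat h\big]\wrt\mu\Big|\le C_R\sigma\|\phi\|_{C^2}\int_{B(x,2R)}|\nabla g|\wrt\mu.\tag{C4}
\end{gather}
The $C^2$ norms are Euclidean, and $C_R$ does not depend on $B$.
\end{definition}

No relation is assumed between $\cL$ and any fixed sub-Laplacian on $\BG$. Such an operator appears only after homogenisation, and it may vary with the position and the scale.

\begin{theorem}\label{t: rigid}
A Carnot frame at small (respectively large) scales is rigid at small (respectively large) scales.
\end{theorem}

\begin{proof}
Set $n_1:=q+3\stp$ and $\kappa:=\kappa_0/(n_1+2)$, and let $\widehat h$ be the Poisson integral of $h$. For each positive integer $k$ and each $Z=(x,t)$, choose measurably a cube $Q$ of diameter at most $Ckt$ whose interior contains $B(x,kt)$. By Lemmata~\ref{l: correctors}~(i) and~\ref{l: telescoping}~(ii),
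\[
\beta_k(Z):=\beta(Q)+\BE_Z|\widehat h-\widehat h(Z)|
\]
is a Carleson function.

Suppose that the conclusion fails for some $K$ and $\eta$. Then, for every $k$ and every constant $\Lambda_k$, some point $Z$ and some system violate \eqref{f: rigid} with $R=k$, $\beta=\beta_k$ and $C=\Lambda_k$. We omit the index $k$ from these objects and write $\varrho$ for $\varrho(t)$. Rescale at $B=B(x,t)$, so that $Z=(x,1)$, and normalise so that $\bU(Z)=(1,\nu)$. Set
\[
\vep:=\osc_Z\bU,\qquad G:=1+\fint_{B(x,2k)}|\nabla g|\wrt\mu .
\]
Then $|\nu|\le K$, $0<\vep\le2K$, and
\begin{equation}\label{f: small}
[\bU-\bU(Z)]_{Z,k}\le\vep/\eta,\qquad [\bU^\perp]_{Z,k}+\beta_k(Z)+\varrho\,G\le\vep/\Lambda_k .
\end{equation}
We let $\Lambda_k$ grow so fast that $\vep/\Lambda_k$, multiplied by any of the constants depending on $k$ that occur below, is $o(\vep)$. In particular $\varrho\to0$ and $\sigma=\varrho^{n_1+2}$.

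From now on $R$ denotes an arbitrary fixed number, $k$ tends to infinity, and we pass to subsequences freely. We may assume that $\nu$, $\widehat h(Z)$ and $\bar a^Q$ converge to $\bar\nu$, $\bar h$ and $\bar a$.

\smallskip
\textit{Step I: passage to the limit.}
Given a test function $\psi$ on $\BG$, a point $y$ in $B(x,R)$ and $s$ in $[\varrho,R]$, set
\[
\psi_{y,s}(\xi):=s^{-q}\psi\big(\delta_{1/s}(\Pi(y)^{-1}\xi)\big).
\]
Its $C^3$ norm is $O(s^{-n_1})$, so $\sigma\|\psi_{y,s}\|_{C^3}=O(\varrho^2)$. It follows from (C1)--(C3) that $\mu(B(y,s))\asymp s^q$, that $\psi_{y,s}^\flat$ is supported in $B(y,Cs)$, and that $|\psi_{y,s}^\flat|+s|\nabla\psi_{y,s}^\flat|\le Cs^{-q}$. Let $V$ be harmonic with boundary values $F$. Lemma~\ref{l: trace}, averaged over $t$ in $(s/2,s)$, gives
\begin{equation}\label{f: bump}
\Big|\int F\,\psi_{y,s}^\flat\wrt\mu\Big|\le Cs^{-q-1}\int_0^{3s}\!\!\int_{B(y,Cs)}|V|\wrt\mu\wrt t .
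\end{equation}
Apply this to $\widehat h-\widehat h(Z)$, and use Lemma~\ref{l: EZ}, \eqref{f: small} and (C3). We find that the image of $\mu$ under $\Pi$ tends vaguely to $\bar h^{-1}\mathrm d\xi$.

We say that functions $V_k$ \textit{converge} to a continuous function $V$ on $\BG\times(0,\infty)$ if $V_k(y,t)-V(\Pi(y),t)\to0$ uniformly on each set $B(x,R)\times[1/R,R]$. Harmonic functions that are bounded in $L^1$ on each of these sets have a convergent subsequence, by \eqref{f: Moser}, (C1) and the Arzel\`a--Ascoli argument. Thus, by \eqref{f: small},
\begin{equation}\label{f: limit}
(\bU-\bU(Z))/\vep\to(1,\bar\nu)\,V
\end{equation}
for some scalar function $V$, which satisfies \eqref{f: growth} by Fatou's lemma. Clearly $V(0,1)=0$. By the definition of $\vep$, the function $V$ does not vanish identically. We shall contradict this by means of Proposition~\ref{p: Liouville}.

\smallskip
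\textit{Step II: the limit equation.}
Write $\chi$ and $J$ for $\chi^Q$ and $J^Q$. By Lemma~\ref{l: correctors}~(ii), $\|\chi\|_2=o(\vep)$. Divide $Q$ into its descendants $Q'$ of the first generation whose diameters are at most $1/k$. By Lemma~\ref{l: correctors}~(iii), replacing $J$ and $\bar a^Q$ by $J^{Q'}$ and $\bar a^{Q'}$ on each $Q'$ produces an error $o(1)$ in $L^2(Q)$. Hence $J$ is bounded in $L^2(B(x,R))$ and, by \eqref{f: abar},
\begin{equation}\label{f: flux}
\int\phi^\flat\,J_i\cdot\omega_j\wrt\mu\to\frac{\bar a_{ij}}{\bar h}\int_\BG\phi\wrt\xi\qquad\forall\phi\in C_c(\BG).
\end{equation}
For the same reason, $\limsup\int_B|\sum p_iJ_i|^2\wrt\mu\le C\,\bar ap\cdot p$ for all $p$ in $\BR^m$.

Set $\ell_p:=\sum p_i\,\xi_i\circ\Pi$. By (C2), $\nabla\ell_p=\sum p_i\omega_i+o(\vep)$ on $Q$, uniformly for bounded $p$. So the function $\ell_p+\sum p_i\chi_i$ has gradient $\sum p_iJ_i+o(1)$, while its mean oscillation on $B$ is at least $|p|/C-o(1)$. By Poincar\'e's inequality, $\bar a$ is positive definite.

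We \textit{claim} that every limit $V'$ of harmonic functions $V_k$ satisfies
\begin{equation}\label{f: homogenised}
\partial_t^2V'+\sum\bar a_{ij}Y_iY_jV'=0 .
\end{equation}
Take test functions $\phi$ on $\BG$ and $\zeta$ on $(0,\infty)$, and set $\phi^\sharp:=\phi^\flat+\sum\chi_i(Y_i\phi)^\flat$. Then $\phi^\sharp=\phi^\flat+o(1)$ and $\nabla\phi^\sharp=\sum(Y_i\phi)^\flat J_i+o(1)$ in $L^2$. The gradients of the $V_k$ are locally bounded in $L^2$ by \eqref{f: Moser}, and $J_i$ is orthogonal to $\nabla W_0(Q)$. Therefore
\begin{align*}
\iint\zeta''\,V_k\,\phi^\sharp&=\iint\zeta\,\nabla V_k\cdot\nabla\phi^\sharp
=-\sum_i\iint\zeta\,V_k\,J_i\cdot\nabla(Y_i\phi)^\flat+o(1)\\
&=-\sum_{i,j}\iint\zeta\,V_k\,(Y_jY_i\phi)^\flat\,J_i\cdot\omega_j+o(1).
\end{align*}
The claim now follows from \eqref{f: flux}.

\smallskip
\textit{Step III: $g$ is close to a linear function.}
Set
\[
p:=\nu/\widehat h(Z),\qquad g_0:=g-g_B-\ell_p,\qquad F_j:=\cX_jg-p_jh .
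\]
Then $F_j$ is the boundary value of the harmonic function $V_j:=U_j-p_j\widehat h$. By \eqref{f: small} and \eqref{f: limit}, $[V_j]_{Z,k}\le C\vep$ and $V_j/\vep\to\bar\nu_jV$. Apply (C3) to $\phi$ and to $(\sum p_i\xi_i)Y_j\phi$, and combine with (C4). We get
\begin{equation}\label{f: parts}
\Big|\int\big[F_j\,\phi^\flat+g_0\,(Y_j\phi)^\flat h\big]\wrt\mu\Big|\le C_{R,k}\,\sigma\|\phi\|_{C^3}\,G .
\end{equation}

Every test function on $\BG$ with integral zero has the form $\sum Y_j\psi^j$, with test functions $\psi^j$ that depend continuously on it. Indeed, it is a Euclidean divergence, hence a sum of derivatives along a basis of left invariant fields, and these fields are commutators of the $Y_j$.

Fix a test function $\varphi\ge0$ with integral $1$, and set $m_s(y):=\int g_0\,\varphi_{y,s}^\flat h\wrt\mu$. By the preceding remark, $\varphi_{y,s}-\varphi_{y,2s}=s\sum Y_j\psi^j_{y,s}$ for some fixed $\psi^j$. So \eqref{f: parts} and \eqref{f: bump} give, for $\varrho\le s\le1$,
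\[
\int_{B(x,R)}|m_s-m_{2s}|\wrt\mu\le C_R\,s^{1/2}\vep+C_{R,k}\,\varrho^2G .
\]
The same argument, applied to $\varphi_{y,1}-\varphi_{x,1}$, gives $|m_1(y)-m_1(x)|\le C_R\vep$ on $B(x,R)$. If $\varrho\le s\le2\varrho$, then (C3) and Poincar\'e's inequality on balls of radius $Cs$ give $\int_{B(x,R)}|g_0-m_s|\wrt\mu\le C_{R,k}\,\varrho\,G$. Summing over dyadic $s$ and using \eqref{f: small}, we conclude that
\begin{equation}\label{f: g0}
\int_{B(x,R)}|g_0-c|\wrt\mu\le C_R\,\vep,\qquad\text{where }c:=m_1(x).
\end{equation}
Since $|c|\le C_kG$, (C3) shows that \eqref{f: parts} also holds with $g_0-c$ in place of $g_0$.

\smallskip
\textit{Step IV: the boundary condition.}
Let $\ell'$ be the function in $\ell_p+W_0(Q)$ such that $\cL\ell'=0$ in the interior of $Q$. The gradient of $\ell'-\ell_p-\sum p_i\chi_i$ is the projection of $\sum p_i\omega_i-\nabla\ell_p$ onto $\nabla W_0(Q)$. By \eqref{f: Friedrichs} and Step II, $\|\ell'-\ell_p\|_{L^2(Q)}=o(\vep)$. The functions
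\[
v_k:=(u+t-g_B-\ell'-c)/\vep
\]
are harmonic on $B(x,k)\times(0,\infty)$, and
\begin{equation}\label{f: vk}
v_k(\cdot,t)=\frac{g_0-c}\vep+\frac{\ell_p-\ell'}\vep-\int_0^t\frac{w(\cdot,s)-1}\vep\wrt s .
\end{equation}
By \eqref{f: small}, the last integral has norm at most $C_R\,t^{1/2}$ in $L^1(B(x,R))$ for $t\le R$. By \eqref{f: g0}, the $v_k$ therefore converge to some function $v$, and $\partial_tv=-V$.

Both $v$ and $V$ satisfy \eqref{f: homogenised} and are locally integrable up to $t=0$. Hence they are of class $C^1$ in $t\ge0$, with values in distributions on $\BG$. By \eqref{f: vk} and (C3), letting first $k\to\infty$ and then $t\to0$,
\[
\vep^{-1}\int(g_0-c)(Y_j\phi)^\flat h\wrt\mu\to\langle v(\cdot,0),Y_j\phi\rangle .
\]
Apply Lemma~\ref{l: trace} to $V_j/\vep$; its right hand side is $O(t^{1/2})$ uniformly in $k$. In the same way we get
\[
\vep^{-1}\int F_j\,\phi^\flat\wrt\mu\to\frac{\bar\nu_j}{\bar h}\,\langle V(\cdot,0),\phi\rangle .
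\]
Thus \eqref{f: parts} yields $Y_jv=(\bar\nu_j/\bar h)V$ at $t=0$. Since $\partial_tV=-\partial_t^2v=\sum\bar a_{ij}Y_iY_jv$, we find that
\[
\partial_tV=\bar h^{-1}\sum\bar a_{ij}\bar\nu_j\,Y_iV\qquad\text{at }t=0 .
\]
By Proposition~\ref{p: Liouville}, $V$ is constant. Hence $V=0$, which contradicts Step~I.
\end{proof}

\section{Maximal inequalities}\label{s: Maximal}

Here $M$ may be compact or not. Our aim is the following estimate.

\begin{theorem}\label{t: area}
Suppose that $M$ has an admissible family $\cX$ that is rigid at small (respectively large) scales, and let $I$ be $(0,1)$ (respectively $(1,\infty)$). For every $\epsilon>0$ there exists $C$ such that
\[
\|S_If\|_1\le\epsilon\|f\|_{H^1}+C\big(\|f\|_1+\|\nabla g\|_1\big)
\]
whenever $g$ is in the domain of $\cL^{1/2}$ and $f=\cL^{1/2}g$ is in $H^1(M)$.
\end{theorem}

Fix such $g$ and $f\neq0$, and set $\sX:=\|f\|_1+\|\nabla g\|_1$. Let $u$ and $\bU$ be the Poisson integrals of $g$ and of $\bF:=(f,\cX g)$. They form a system on $M$, and $w=\cP_tf$. Choose $\gamma$ larger than the doubling dimension of $M$, and define
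\[
\cN(x,t):=\sup_{(y,s)\in\Sigma}|\bU(y,s)|\Big(\frac s{s+t+d(x,y)}\Big)^\gamma .
\]
This function satisfies \eqref{f: weight}, and $\cN(\cdot,0)$ is the tangential maximal function of $\bU$. By the usual comparison of the latter with $\cP^*\bF$ \cite{FS}, by \eqref{f: known} and by admissibility,
\begin{equation}\label{f: N}
\sN:=\int\cN(\cdot,0)\wrt\mu\le C\|f\|_{H^1}.
\end{equation}
The weight $\cN$ is positive and locally Lipschitz in $\Sigma$, and it varies by a bounded factor on each $\cW(Z)$. From the definition and \eqref{f: weight},
\begin{equation}\label{f: gradient N}
|\bU|\le2^\gamma\cN,\qquad t|\partial_t\cN|\le\gamma\cN,\qquad|\Nabla\cN|\le C|\partial_t\cN| .
\end{equation}
As $\cN$ is nonincreasing in $t$, the measure $\mathrm d\varpi:=|\partial_t\cN|\wrt\mu\wrt t$ has mass at most $\sN$.

Define the \textit{defect} and the \textit{mean oscillation} of $\bU$ by
\[
D(Z):=\BE_Z|\bU|-|\bU(Z)|\ge0,\qquad A(Z):=\BE_Z|\bU-\bU(Z)| .
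\]
The function $t\mapsto\|\bU(\cdot,t)\|_1$ is nonincreasing and at most $C\sX$. Telescoping as in Lemma~\ref{l: telescoping}, we get
\begin{equation}\label{f: defect}
\int_\Sigma D\wrt\lambda\le C\sX .
\end{equation}
Suppose that $D(Z)\le|\bU(Z)|\ne0$, and set $\be:=\bU(Z)/|\bU(Z)|$. Then $\big|\bU-|\bU|\be\big|^2=2|\bU|(|\bU|-\bU\cdot\be)$, and the last factor has expectation $D(Z)$. By Schwarz's inequality,
\begin{equation}\label{f: perp}
\BE_Z|\bU^\perp|\le\BE_Z\big|\bU-|\bU|\be\big|\le2\big(|\bU(Z)|\,D(Z)\big)^{1/2}.
\end{equation}

\begin{lemma}\label{l: entropy}
There exists $C$ such that, for all $\delta$ in $(0,1/2)$,
\[
\int_{\{|\bU|\ge\delta\cN,\ D\le|\bU|\}}\cN\,\frac{A^2}{|\bU|^2}\wrt\lambda\le C\log(1/\delta)\,\sN+C\sX/\delta .
\]
\end{lemma}

\begin{proof}
The function $\varphi(y):=\log(1+1/(y+\delta))$ is convex on $[0,\infty)$, and $-1/\delta\le\varphi'\le0$. Set $\Phi(Z,n):=n\varphi(|\bU(Z)|/n)$, so that $0\le\partial_n\Phi\le C\log(1/\delta)$. Define
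\[
\cE(Z):=\BE_Z\Phi(\cdot,\cN(Z))-\Phi(Z,\cN(Z))+D(Z)/\delta .
\]
With $y:=|\bU|/\cN(Z)$ and $y_0:=|\bU(Z)|/\cN(Z)$, we have
\[
\cE(Z)\ge\cN(Z)\,\BE_Z\big[\varphi(y)-\varphi(y_0)-\varphi'(y_0)(y-y_0)\big]\ge0 .
\]
By Lemma~\ref{l: telescoping}~(i) and \eqref{f: defect}, $\int\cE\wrt\lambda\le C\log(1/\delta)\sN+C\sX/\delta$.

Now let $Z$ be in the domain of integration, and set $z:=y/y_0-1$. Since $\delta\le y_0\le2^\gamma$, we have $\varphi''\ge1/(Cy_0^2)$ on $[0,2y_0]$. By convexity, the bracket above is at least $z^2/(C(1+|z|))$. As $\BE_Z|z|\le3$, Schwarz's inequality gives $\cN(Z)(\BE_Z|z|)^2\le C\cE(Z)$. By \eqref{f: perp},
\[
A(Z)\le|\bU(Z)|\,\BE_Z|z|+2\big(|\bU(Z)|\,D(Z)\big)^{1/2}.
\]
Hence $\cN A^2/|\bU|^2\le C\cE+CD/\delta$ at $Z$, and the lemma follows.
\end{proof}

Let $[t_1,t_2]$ be a compact subinterval of $I$. Let $\zeta$ be a smooth function with values in $[0,1]$, equal to $1$ on $[t_1,t_2]$, supported in $[2t_1/3,3t_2/2]$, and such that $|t\zeta'|\le C$. No constant below depends on $\zeta$.

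\begin{lemma}\label{l: Green}
Suppose that $\Phi(\by,n)$ is smooth on $\BR^{1+m}\times(0,\infty)$ and homogeneous of degree $1$, and that $\Phi(0,n)=0$. Then, with the derivatives of $\Phi$ evaluated at $(\bU,\cN)$,
\[
\Big|\int\zeta\,\Phi_n\wrt\varpi+\int\zeta\,t^2\big[\Phi_{\by\by}(\Nabla\bU,\Nabla\bU)+\Phi_{\by n}\cdot\langle\Nabla\bU,\Nabla\cN\rangle\big]\wrt\lambda\Big|\le C_\Phi\,\sX .
\]
\end{lemma}

\begin{proof}
Test the equation for $\bU$ with $t\,\zeta\,\Phi_\by(\bU,\cN)$. On the support of $\zeta$ the functions $|\Nabla\bU|$, $|\Nabla\bU|^2/\cN$ and $|\Nabla\cN|$ are integrable, by \eqref{f: Moser} and \eqref{f: gradient N}. So a cut-off in the variable $x$ may be removed. Now
\[
\Phi_\by\cdot\partial_t\bU=\partial_t[\Phi(\bU,\cN)]+\Phi_n|\partial_t\cN| .
\]
Hence the expression to be estimated equals $\iint\zeta'\,(\Phi-t\,\Phi_\by\cdot\partial_t\bU)\wrt\mu\wrt t$. It remains to note that $|\Phi|\le C_\Phi|\bU|$, $|\Phi_\by|\le C_\Phi$ and $\|\bU(\cdot,t)\|_1+\|t\partial_t\bU(\cdot,t)\|_1\le C\sX$.
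\end{proof}

\begin{proof}[Proof of Theorem~\ref{t: area}]
Apply Lemma~\ref{l: Green} to $\Phi=y_0^2/n$, where $y_0$ is the first component of $\by$. By Schwarz's inequality and \eqref{f: gradient N},
\begin{equation}\label{f: first}
\int\zeta\,t^2\,\frac{|\Nabla w|^2}\cN\wrt\lambda\le C\int\zeta\,\frac{w^2}{\cN^2}\wrt\varpi+C\sX .
\end{equation}
We \textit{claim} that, for every $c$ in $(0,1)$,
\begin{equation}\label{f: claim}
\int_{\{|w|\ge c\cN\}}\zeta\wrt\varpi\le c^2\,\sN+C_c\,\sX .
\end{equation}
Given the claim, \eqref{f: first} shows that $\int_{M\times I}t^2|\Nabla w|^2\cN^{-1}\wrt\lambda\le Cc^2\sN+C_c\sX$, with $C$ independent of $c$. Since $\cN(y,t)\le\cN(x,0)$ when $d(x,y)<t$, Schwarz's inequality and Fubini's theorem give
\[
\|S_If\|_1\le C\,\sN^{1/2}\big(c^2\sN+C_c\sX\big)^{1/2}\le Cc\,\sN+C_c\sX .
\]
By \eqref{f: N}, this proves the theorem.

It remains to prove the claim. From now on constants may depend on $c$. Their dependence on two further small parameters $\eta$ and $\delta$ is displayed. Set $c_1:=2^{-\gamma-1}c$ and $L:=\log(1/\delta)$.

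Let $\chi$ be a smooth function on $\BR^{1+m}\setminus\{0\}$, homogeneous of degree $0$, with values in $[0,1]$. We require that $\chi=1$ where $|y_0|\ge2c_1|\by|$, and that $\chi=0$ where $|y_0|\le c_1|\by|$. Let $\psi\ge0$ be smooth, equal to $0$ on $[0,1]$ and to the logarithm on $[3,\infty)$. Set
\[
\Phi(\by,n):=n\,\chi(\by)\,\psi\big(|\by|/(\delta n)\big).
\]
Assume that $|\by|\le2^\gamma n$. Then $\Phi_n\ge-C$, and $\Phi_n\ge\log(c/\delta)-1$ where $|y_0|\ge cn$, provided that $\delta<c/3$. For a vector $\mathbf v$, let $\mathbf v^\circ$ be its component orthogonal to $\by$. The first and second derivatives of $\chi$ in the direction $\mathbf v$ are $O(|\mathbf v^\circ|/|\by|)$ and $O(|\mathbf v||\mathbf v^\circ|/|\by|^2)$. Hence
\[
|\Phi_{\by\by}(\mathbf v,\mathbf v)|+n\,|\Phi_{\by n}\cdot\mathbf v|^2\le Cn\,\frac{|\mathbf v|^2+L^2|\mathbf v^\circ|^2}{|\by|^2}.
\]
The derivatives of $\Phi$ at $(\bU,\cN)$ vanish outside $E:=\{|w|\ge c_1|\bU|,\ |\bU|\ge\delta\cN\}$. Thus Lemma~\ref{l: Green} and \eqref{f: gradient N} give
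\begin{equation}\label{f: second}
\big(\log(c/\delta)-1\big)\int_{\{|w|\ge c\cN\}}\zeta\wrt\varpi\le C\sN+C_\delta\sX+C\int\Theta\wrt\lambda,
\end{equation}
where
\[
\Theta:=\mathbf 1_E\,\zeta\,t^2\cN\,\frac{|\Nabla\bU|^2+L^2|(\Nabla\bU)^\circ|^2}{|\bU|^2}.
\]

We estimate the average of $\Theta$ over
\[
\cW'(Z):=B(x,\varkappa t)\times\big((1-\varkappa)t,(1+\varkappa)t\big),
\]
where $\varkappa<1/10$ will depend only on $c$. There are two cases.

If $D(Z)>|\bU(Z)|$, then Lemma~\ref{l: EZ} shows that $|\bU|^2\le CD(Z)\cN(Z)$ on $\cW(Z)$. By \eqref{f: Moser} and the definition of $E$, the average is at most $C_\delta D(Z)$.

If $D(Z)\le|\bU(Z)|$, then $|\bU|\le C|\bU(Z)|$ on $\cW(Z)$. By \eqref{f: Moser}, we may choose $\varkappa$ so that $|\bU-\bU(Z)|\le(c_1/4)|\bU(Z)|$ on $\cW'(Z)$. The average then vanishes unless $Z$ belongs to
\[
\cG:=\big\{|w|\ge c_1|\bU|/2,\ \ |\bU|\ge\delta\cN/C,\ \ D\le|\bU|\big\}
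\]
and $t\le2$ (respectively $t\ge1/2$). We include the last condition in the definition of $\cG$. By \eqref{f: perp} and Lemma~\ref{l: EZ}, $|\bU^\perp|^2\le C|\bU(Z)|D(Z)$ on $\cW(Z)$. In particular, on $\cW'(Z)$ the angle between $\bU$ and $\bU(Z)$ is at most $C(D(Z)/|\bU(Z)|)^{1/2}$. So, by \eqref{f: Moser},
\[
\fint_{\cW'(Z)}t^2|\Nabla\bU|^2\le C(\osc_Z\bU)^2,\qquad\fint_{\cW'(Z)}t^2|(\Nabla\bU)^\circ|^2\le C|\bU(Z)|\,D(Z).
\]

Integrating in $Z$ and using \eqref{f: defect}, we obtain
\begin{equation}\label{f: Theta}
\int\Theta\wrt\lambda\le C\int_\cG\cN\,\frac{(\osc_Z\bU)^2}{|\bU|^2}\wrt\lambda+C_\delta\sX .
\end{equation}
On $\cG$ we may apply \eqref{f: rigid}, with $K$ depending on $c$ but \textit{not} on $\delta$. We bound its first two terms by Lemma~\ref{l: EZ} and \eqref{f: perp}, and its last term by \eqref{f: Poisson}. Since also $\osc_Z\bU\le C|\bU(Z)|$, we get
\[
(\osc_Z\bU)^2\le C\eta^2A^2+C_\eta\Big[\beta^2|\bU|^2+|\bU|\,D+|\bU|\,\varrho(t)\,\cP_t(|f|+|\nabla g|)\Big].
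\]
Here $\beta$ depends on $\eta$ and $c$ only. Insert this in \eqref{f: Theta}, and use Lemma~\ref{l: entropy}, Carleson's embedding theorem, \eqref{f: defect} and the finiteness of $\int_0^\infty\varrho(t)\wrt t/t$. Then \eqref{f: second} becomes
\[
\int_{\{|w|\ge c\cN\}}\zeta\wrt\varpi\le\frac{C\eta^2\log(1/\delta)+C_\eta}{\log(c/\delta)-1}\,\sN+C_{\eta,\delta}\,\sX .
\]
Choosing first $\eta$ and then $\delta$ small gives \eqref{f: claim}.
\end{proof}

\section{Analysis of the Riesz transform}\label{s: Riesz}

\subsection{Small scales}

\begin{lemma}\label{l: small}
Suppose that $M$ is noncompact and of type {\rm(b)}. Suppose that at each point there are coordinates, with values in a fixed Carnot group, whose composition $\Pi$ with $\delta_{1/r}$ has the following two properties as $r\to0$, in $C^\infty_\loc$ and uniformly in the point:
\begin{enumerate}
\item[(i)] $\Pi_*(rX_j)=Y_j+O(r)$;
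\item[(ii)] the density of $\Pi_*\mu$, normalised at the origin, is $1+O(r)$.
\end{enumerate}
Then $(X_1,\dots,X_m)$ is a Carnot frame at small scales.
\end{lemma}

\begin{proof}
Take $h=1$ and $\kappa_0=1/\stp$, and let the $\omega_j$ be the standard basis of $\BR^m$. Conditions (C2) and (C3) are immediate. Condition (C4) follows by integrating by parts and using Poincar\'e's inequality, because the divergence of $rX_j$ is $O(r)$.

To prove (C1), compare the curves with the same controls for the fields $\Pi_*(rX_j)$ and $Y_j$. By Gronwall's lemma, their endpoints are at Euclidean distance $O(r)$. On compact sets both control distances are at most a uniform multiple of the Euclidean distance to the power $1/\stp$ \cite{NSW}. So they differ by $O(r^{1/\stp})$.
\end{proof}

The lemma applies to linearly independent left invariant H\"ormander fields on a Lie group. Indeed, take exponential coordinates adapted to the filtration by commutators, and use the Campbell--Hausdorff formula. For general fields we use the lifting of Rothschild and Stein.

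\begin{proposition}\label{p: Hormander}
If $M$ is compact and of type {\rm(b)}, then $(X_1,\dots,X_m)$ is rigid at small scales.
\end{proposition}

\begin{proof}
We recall three facts from \cite{RS,NSW,Sa}; see also \cite{BB}. Suppose that commutators of length at most $\stp$ span the tangent space, and let $\BG$ be the free nilpotent group of step $\stp$ on $m$ generators.
\begin{enumerate}
\item[(i)] Each point $x_0$ has a neighbourhood $O$ such that, for some cube $O'$ in a Euclidean space, there are fields
\[
\widetilde X_j=X_j+\sum_lu_{jl}(x,y_1,\dots,y_{l-1})\,\partial_{y_l}
\]
on $O\times O'$ that are free up to step $\stp$ and span at step $\stp$.
\item[(ii)] For any such free system, canonical coordinates with values in $\BG$ satisfy (i) and (ii) of Lemma~\ref{l: small}, locally uniformly in the point.
\item[(iii)] The projection $\pi$ onto $O$ maps each small lifted ball $\widetilde B$ onto the ball $B$ of the same radius, and $\fint_{\widetilde B}F\circ\pi\le C\fint_BF$ for all $F\ge0$.
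\end{enumerate}
Endow $O\times O'$ with the measure $\mu\otimes\mathrm dy$ and with the coefficients $a_{ij}\circ\pi$. The vertical part of $\widetilde X_j$ is divergence free, so harmonic functions lift to harmonic functions.

We extend this structure to a complete space. By (ii), after dilating the coordinates at $(x_0,0)$ and multiplying the fields by a constant, we may write them as $Y_j+R_j$ on $\{|\xi|\le3\}$, with $R_j$ as small in $C^\stp$ as we wish. Multiply $R_j$ by a cut-off equal to $1$ on $\{|\xi|\le2\}$, patch the density and the coefficients likewise, and undo the constant factor. We obtain a manifold $\widetilde M$, with a free system, that agrees with $O\times O'$ near $(x_0,0)$ and with $\BG$ outside a compact set.

The manifold $\widetilde M$ satisfies \eqref{f: PI}. At small scales this follows from \cite{NSW,Je}. At large scales it follows from the discretisation argument of \cite{CSC}, because $\widetilde M$ is quasi-isometric to $\BG$. By (ii), Lemma~\ref{l: small} and Theorem~\ref{t: rigid}, its fields are rigid at small scales.

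Now let $x$ be near $x_0$, let $y$ be in a small cube $O''$ centred at $0$, and let $t$ be small in terms of $R$. A system on $B(x,2Rt)$ lifts to a system on the ball of $\widetilde M$ with centre $(x,y)$ and the same radius. Apply \eqref{f: rigid} to the lifted system, with Carleson function $\widetilde\beta$, and average over $y$. By (iii), we obtain \eqref{f: rigid} on $M$, with $C\eta$ in place of $\eta$ and with
\[
\beta(x,t)^2:=\fint_{O''}\widetilde\beta((x,y),t)^2\wrt y .
\]
The set $B(x,r)\times O''$ is covered by lifted balls of radius $r$ that have bounded overlap and lie in $B(x,2r)\times O'$. Hence $\beta$, restricted to $x$ near $x_0$ and $t$ small, is a Carleson function. Finitely many such neighbourhoods cover $M$.
\end{proof}

\subsection{Large scales}

\begin{proposition}\label{p: large}
Suppose that $M$ is noncompact and quasi-isometric to a simply connected nilpotent Lie group $\Gamma$. Then $M$ has an admissible Carnot frame at large scales.
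\end{proposition}

\begin{proof}
Let $E_1,\dots,E_n$ be a basis of left invariant fields on $\Gamma$ adapted to the lower central series, with $E_1,\dots,E_m$ spanning a complement of the derived algebra. In exponential coordinates, $\Gamma$ has the same underlying space and Haar measure as its graded group $\BG$. The product of $\Gamma$, conjugated by $\delta_r$, equals that of $\BG$ plus a polynomial with coefficients $O(1/r)$. Hence, for $z_0$ in $\Gamma$ and $r\ge1$, the function $\phi_r(z):=\phi(\delta_{1/r}(z_0^{-1}z))$ satisfies
\begin{equation}\label{f: contraction}
\begin{gathered}
E_j\phi_r=r^{-1}(Y_j\phi)_r+O(r^{-2})\quad(j\le m),\\
E_j\phi_r=O(r^{-2})\quad(j>m),\qquad E_iE_j\phi_r=O(r^{-2}).
\end{gathered}
\end{equation}
The implied constants are at most $C_R\|\phi\|_{C^2}$ when $\phi$ is supported in $\{|\xi|\le R\}$.

Let $\{x_i\}$ be a maximal $1$-separated subset of $M$. Let $\{\psi_i\}$ be a uniformly Lipschitz partition of unity subordinate to the balls $B(x_i,2)$, with $\int\psi_i\wrt\mu\asymp1$. Given a quasi-isometry $\pi_0:M\to\Gamma$, define $\pi(x)$ to be the solution $z$ of
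\[
\sum_i\psi_i(x)\log\big(z^{-1}\pi_0(x_i)\big)=0 .
\]
This is the centre of mass of \cite{BK}. Solving successively modulo the terms of the lower central series shows that $z$ exists, is unique and depends polynomially on the data. The construction commutes with left translations. So $\pi$ is a Lipschitz map at bounded distance from $\pi_0$. Let $\omega_1,\dots,\omega_n$ be the bounded sections for which $\nabla(\Phi\circ\pi)=\sum_j(E_j\Phi)\circ\pi\;\omega_j$ for all smooth $\Phi$.

Choose a partition of unity $\{\vartheta_i\}$ on $\Gamma$, with uniformly bounded derivatives, such that $\vartheta_i$ is supported within a bounded distance of $\pi(x_i)$ and $\int\vartheta_i\asymp1$. Set $\psi_i':=\psi_i/\int\psi_i\wrt\mu$, and define
\[
\widetilde g:=\sum_i\Big(\int g\,\psi_i'\wrt\mu\Big)\vartheta_i,\qquad
\cX_jg:=\sum_i\Big(\int_\Gamma\vartheta_i\,E_j\widetilde g\Big)\psi_i',\qquad
h:=\sum_i\Big(\int_\Gamma\vartheta_i\Big)\psi_i' ,
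\]
for $j\le m$. By Poincar\'e's inequality, $|\cX_jg(x)|\le C\int_{B(x,C)}|\nabla g|\wrt\mu$. Moreover $\int\cX_jg\wrt\mu=\int_\Gamma E_j\widetilde g=0$ for $g$ in $W^{1,1}(M)$. By Lemma~\ref{l: admissible}~(ii), $\cX$ is admissible.

To the ball $B=B(x,r)$ we attach the measure $r^{-q}\mu$ and the map $\Pi(y):=\delta_{1/r}(\pi(x)^{-1}\pi(y))$. Thus $\phi^\flat=\phi_r\circ\pi$, with $z_0=\pi(x)$. Take $\kappa_0=1/\stp$.

The distance from the identity in $\Gamma$ is comparable to $|\cdot|$, up to additive constants \cite{Gu}. Together with the comparison of the two products, this gives (C1). Condition (C2) follows from \eqref{f: contraction}.

For the other two conditions we use the following remark. Replacing a function $\Phi$ by $\Phi(\pi(x_i))$ on the support of $\vartheta_i$, and $\Phi\circ\pi$ by the same constant on the support of $\psi_i$, produces errors bounded by a multiple of the Lipschitz constant of $\Phi$. With $\Phi=\phi_r$ this gives (C3). With $\Phi=\phi_r$ and $\Phi=E_j\phi_r$ it gives, before rescaling,
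\begin{align*}
\int\phi^\flat\,\cX_jg\wrt\mu&\approx\int_\Gamma\phi_r\,E_j\widetilde g=-\int_\Gamma(\widetilde g-g_B)\,E_j\phi_r\\
&\approx-r^{-1}\int(g-g_B)(Y_j\phi)^\flat h\wrt\mu .
\end{align*}
By \eqref{f: contraction}, the two errors are at most
\[
C_R\|\phi\|_{C^2}\int_{B(x,2Rr)}\big(r^{-1}|\nabla g|+r^{-2}|g-g_B|\big)\wrt\mu .
\]
Poincar\'e's inequality now yields (C4).
\end{proof}

\subsection{The main result}

\begin{theorem}\label{t: main}
Suppose that one of the following holds:
\begin{enumerate}
\item[(i)] $M$ is a Riemannian manifold with bounded geometry, quasi-isometric to a finitely generated group or to a connected Lie group of polynomial growth, and $\cL$ is its nonnegative Laplace--Beltrami operator;
\item[(ii)] $M$ is a connected Lie group of polynomial growth, $\mu$ is a Haar measure, and $\cL=-\sum X_ia_{ij}X_j$, where the $X_j$ are left invariant and satisfy H\"ormander's condition;
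\item[(iii)] $M$ is a compact connected manifold with a smooth positive measure, and $\cL=\sum X_i^*a_{ij}X_j$, where the $X_j$ are smooth and satisfy H\"ormander's condition.
\end{enumerate}
In {\rm(ii)} and {\rm(iii)}, let $(a_{ij})$ be measurable, real symmetric, bounded and uniformly elliptic. Then $H^1_\cR(M)=H^1(M)$, and
\[
\|f\|_{H^1}\asymp\|f\|_1+\|\cR f\|_1 .
\]
\end{theorem}

\begin{proof}
In (ii) we may assume that $M$ is noncompact, for compact groups fall under (iii). After changing $(a_{ij})$, we may also assume that the $X_j$ are linearly independent.

In (i) and (ii), $M$ is quasi-isometric to a simply connected nilpotent Lie group \cite{Gr,Br}. The standing assumptions hold by \cite{CSC} in case (i), by \cite{Gu,NSW,SC} in case (ii), and by \cite{NSW,Je} in case (iii); see also \cite{HaK}. By Lemma~\ref{l: admissible}~(i), only the inequality
\begin{equation}\label{f: main}
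\|f\|_{H^1}\le C\big(\|f\|_1+\|\cR f\|_1\big)
\end{equation}
has to be proved.

Suppose first that $f=\cL^{1/2}g$, with $g$ in the domain of $\cL^{1/2}$, and that $f$ is in $H^1(M)$. By \eqref{f: known}, it suffices to prove the estimate of Theorem~\ref{t: area} for both $I=(0,1)$ and $I=(1,\infty)$, and then to absorb the term $\epsilon\|f\|_{H^1}$.

Consider $I=(1,\infty)$. In cases (i) and (ii) the estimate follows from Proposition~\ref{p: large} and Theorems~\ref{t: rigid} and~\ref{t: area}. In case (iii), the spectral gap gives $\|S_If\|_1\le C\|f\|_1$.

Consider $I=(0,1)$. In case (ii) the fields $X_j$ are divergence free. So they are admissible by Lemma~\ref{l: admissible}~(ii), and rigid by Lemma~\ref{l: small} and Theorem~\ref{t: rigid}. In case (iii) they are admissible and rigid by Lemma~\ref{l: admissible}~(iii) and Proposition~\ref{p: Hormander}. In both cases Theorem~\ref{t: area} applies.

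In case (i) we use the theorem of Meda and Veronelli \cite[Theorem~7.9]{MV}: for $\tau$ large,
\[
\|f\|_{\mathfrak h^1}\le C\big(\|f\|_1+\|\nabla(\tau+\cL)^{-1/2}f\|_1\big).
\]
The atoms of $\mathfrak h^1(M)$ are atoms of $H^1(M)$, or $L^2$-normalised functions on balls of radius $1$. The operator $S_I$ is uniformly bounded in $L^1$ on the former by \eqref{f: known}, and on the latter by its $L^2$ boundedness and \eqref{f: Poisson}. Thus $\|S_If\|_1\le C\|f\|_{\mathfrak h^1}$.

Next, write $1-\sqrt{1-z}=\sum_{k\ge1}c_kz^k$, where $c_k>0$ and $\sum c_k=1$. Then
\[
(\tau+\cL)^{-1/2}f=g-\sum_kc_k\,\tau^k(\tau+\cL)^{-k}g ,
\]
and each operator $\tau^k(\tau+\cL)^{-k}$ is an average of the $\cH_s$. By \eqref{f: heat gradient}, the gradient of this function has $L^1$ norm at most $C\|\nabla g\|_1$. This completes the proof of \eqref{f: main} for the functions under consideration.

Finally, let $f$ be any element of $H^1_\cR(M)$, with mean zero if $M$ is compact, and set $g:=\cL^{-1/2}f$. Define
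\[
f_n:=(\cH_{1/n}-\cH_n)f,\qquad g_n:=(\cH_{1/n}-\cH_n)g=\int_{1/n}^n\cL^{1/2}\cH_sf\wrt s .
\]
Then $g_n$ is in the domain of $\cL^{1/2}$, and $f_n=\cL^{1/2}g_n$. The function $f_n$ belongs to $H^1(M)$, being an integrable superposition of molecules. By the first part of the proof and \eqref{f: heat gradient},
\[
\|f_n\|_{H^1}\le C\big(\|f\|_1+\|\nabla g\|_1\big).
\]
Moreover $f_n\to f$ in $L^1_\loc$. A bounded sequence in $H^1(M)$ has a subsequence that converges, against continuous functions with compact support, to an element of $H^1(M)$ satisfying the same bound up to a constant \cite{CW}. Hence $f$ is in $H^1(M)$ and \eqref{f: main} holds.
\end{proof}

By Theorem~\ref{t: main}, the map $f\mapsto(f,\cR f)$ is an isomorphism of $H^1(M)$ onto a subspace of $L^1\times L^1$. The Hahn--Banach theorem and the duality between $H^1$ and $BMO$ \cite{CW} then give the decomposition of Fefferman and Stein.

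\begin{corollary}
Under the assumptions of Theorem~\ref{t: main}, every $b$ in $BMO(M)$ can be written as $b=b_0+\cR^*b_1$, where $b_0$ is a function, $b_1$ is a section, and $\|b_0\|_\infty+\|b_1\|_\infty\le C\|b\|_{BMO}$.
\end{corollary}

\end{document}
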